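\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}

\title{Exponential Convergence of Product Replacement\\ in Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
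\maketitle

\begin{abstract}
We prove that, in a compact Lie group with semisimple identity component, the product replacement walk on sufficiently long tuples equidistributes exponentially fast from every generating tuple.
\end{abstract}

\section{Introduction}

For a compact group $G$, write $\Omega_n(G)$ for the set of $n$-tuples that generate a dense subgroup. In their extension of the Gasch\"utz Lemma to compact groups, Cohen and Gelander showed that such tuples are abundant:

\begin{thm}[Cohen--Gelander \cite{CG}]\label{thm:CG}
Let $G$ be a compact Lie group with $\Omega_n(G)\neq\varnothing$. Then almost every tuple in $G^n$ whose image generates $G/G^\circ$ belongs to $\Omega_n(G)$.
\end{thm}

Haar measure therefore provides a natural notion of a random generating tuple. The product replacement algorithm \cite{CLMNO} tries to produce one out of a given generating tuple, by repeatedly multiplying a random entry by another. Whether it succeeds is a question about the action of $\Aut(F_n)$ on $G^n$. For connected $G$ and $n\geqslant3$ this action is ergodic \cite{Gol,Gel1}, and Gelander \cite{Gel2} asked for a description of all its orbit closures and invariant measures. Such a description was recently obtained by Cantat, Dupont and Martin-Baillon \cite{CDM} for large $n$, and then in \cite{NO} for all $n\geqslant3$. These are qualitative theorems, and they do not by themselves say that the algorithm converges. Property (T) gives a rate in $L^2$, as observed by Lubotzky and Pak \cite{LP}, but when $G$ is infinite an $L^2$ bound says nothing about a prescribed starting tuple.

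We will prove that if $G^\circ$ is semisimple and $n$ is large, then the algorithm converges exponentially fast from \emph{every} generating tuple. We will also show that this fails whenever $G^\circ$ is not semisimple.

The result is a non-abelian counterpart of the theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, which covers $G=\mathbb{R}/\mathbb{Z}$; see \cite{BQ,BH} for other homogeneous spaces. On the torus the rate depends on the Diophantine type of the starting point, whereas here no arithmetic condition appears. For the ordinary random walk on $G$, exponential convergence is known for generators with algebraic entries \cite{BG,BdS}, and for general generators one has a stretched exponential rate \cite{Var}.

From now on $G$ is a compact Lie group of dimension $d\geqslant1$, and generation means topological generation. We use the following notation:

\begin{enumerate}
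\item $m$ is the Haar probability measure of $G$ or of a power of $G$. We abbreviate $\Omega=\Omega_n(G)$, and $m_\Omega$ is the normalised restriction of $m$ to $\Omega$.
\item $\rho$ is the distance of a bi-invariant Riemannian metric on $G$, scaled so that $G^\circ$ has diameter at most $1$; points in different components are at distance $1$. On $G^n$ we take the maximum of the distances in the coordinates, and we set $\|\varphi\|=\|\varphi\|_\infty+\Lip(\varphi)$.
\item A \emph{Nielsen move} replaces the entry $x_i$ of $x\in G^n$ by $x_ix_j^{\pm1}$ or by $x_j^{\pm1}x_i$, for some $j\neq i$. The set of these $4n(n-1)$ moves is $\Sigma$. They are $2$-Lipschitz, preserve $m$ and $\Omega$, and generate an action of the index two subgroup $\SAut(F_n)$ of $\Aut(F_n)$.
\item A step of the \emph{product replacement walk} is the identity with probability $1/2$, and a uniformly chosen Nielsen move otherwise. Its law is $\mu$, and $P\varphi(x)=\sum_g\mu(g)\varphi(gx)$.
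\end{enumerate}

Our main result is the following.

\begin{thm}[Main Theorem]\label{thm:main}
Suppose $G^\circ$ is semisimple. There is $n_0=n_0(G)$ such that for every $n\geqslant n_0$ there are $C_n,c_n,\alpha_n>0$ for which
\[
\Big|P^t\varphi(x)-\int\varphi\,dm_\Omega\Big|\leqslant C_n\,\rho(x,G^n\setminus\Omega)^{-\alpha_n}\,e^{-c_nt}\,\|\varphi\|
\]
for all $x\in\Omega$, all $t\geqslant0$ and all Lipschitz $\varphi:G^n\to\mathbb{R}$.
\end{thm}

The set $\Omega$ is open, so the bound is finite. Any generating tuple can be padded with copies of the identity, so the theorem applies to every finite generating set of $G$. Testing it on bump functions gives an effective form of the density of orbits.

\begin{cor}
Let $G,n$ be as in the Main Theorem and let $x\in\Omega$. Then $x$ can be brought within $\varepsilon$ of any other generating $n$-tuple by $O(\log(1/\varepsilon))$ Nielsen moves. In particular, starting from any finite generating set, every element of $G$ can be approximated within $\varepsilon$ using $O(\log(1/\varepsilon))$ group operations and a bounded number of registers.
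\end{cor}

Since $t$ moves reach at most $(4n^2)^t$ tuples, the exponential rate and the number of moves are optimal up to the constants.

The proof follows the entropy of the walk at small scales, in the spirit of \cite{Hoc}. Averaging over moves creates entropy, while each individual move distorts small balls and may destroy some. We show that the gain is at least a fixed multiple of the missing dimension per coordinate (Proposition \ref{prop:gain}), and that the loss is at most $O(n^{-1/2}\log n)$ times that quantity (Lemma \ref{lem:loss}), up to small errors. The first estimate rests on a stability property of almost invariant measures for Kazhdan groups (Proposition \ref{prop:heal}), which takes the place of an arithmetic hypothesis. Once the dimension is nearly full we finish with the $L^2$ gap, as is done in \cite{BH}.

\section{Main Theorem}

In this section $G^\circ$ is semisimple and $n$ is large in terms of $G$. The letters $C,c$ denote positive constants depending only on $G$, while $C_n$ may also depend on $n$. The notation $o(\cdot)$ always refers to limits taken with $n$ fixed.

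We use two known results besides Theorem \ref{thm:CG}. The first is due to Kaluba, Kielak and Nowak \cite{KKN}: for $n\geqslant6$ the group $\SAut(F_n)$ has property (T), and its Kazhdan constant with respect to the Nielsen moves is at least an absolute constant times $n^{-1/2}$. The second is the Solovay--Kitaev theorem for semisimple groups (see \cite{Dol,Kup,Var}): there is $\varepsilon_0\in(0,1)$ such that if a symmetric subset of $G$ is $\varepsilon_0$-dense, then for every $\varepsilon<1/2$ the products of at most $C\log^C(1/\varepsilon)$ of its elements are $\varepsilon$-dense. (The disconnected case follows at once from the connected one.) We begin with some standard consequences.

\begin{lem}\label{lem:SK}
\begin{enumerate}
\item There is an orthogonal representation $\pi$ of $G$ on some $\mathbb{R}^p$ such that a tuple generates $G$ if and only if its entries have no common non-zero fixed vector. In particular, $\Omega$ is open.
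\item Let $\cK\subseteq\Omega_r(G)$ be compact. For $y\in\cK$ and $f:G\to[0,1]$ put
\[
P_yf(z)=\frac12f(z)+\frac1{4r}\sum_{j=1}^r\big(f(zy_j)+f(zy_j^{-1})\big).
\]
If $\sigma$ is large in terms of $\cK$, $\Lip(f)\leqslant e^{2\sigma}$ and $\ell\geqslant e^\sigma$, then $\|P_y^\ell f-\int f\,dm\|_\infty\leqslant1/\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the Peter--Weyl theorem there is a finite-dimensional translation-invariant space of real functions on $G$ which contains the constants and a function $f$ with $\int f=1$ and $|f|\leqslant1/2$ outside the open $\varepsilon_0$-ball about $1$. Let $\pi$ be the left regular representation on its functions of mean zero. A proper closed subgroup $H$ is not $\varepsilon_0$-dense, so $z\mapsto\int_Hf(hz)\,dh$ is at most $1/2$ somewhere. This function is $H$-invariant and has mean $1$, so $H$ has a non-zero fixed vector in $\pi$. Clearly $G$ has none.

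(2) By compactness, words of bounded length in $y$ are $\varepsilon_0$-dense, uniformly in $y\in\cK$. Hence words of length at most $L$ are $e^{-(2d+2)\sigma}$-dense, with $L$ polynomial in $\sigma$. It follows that
\[
\Var f=\frac12\int\|f(\cdot\,z)-f\|_2^2\,dm(z)\leqslant4rL^2\langle f-P_yf,f\rangle+e^{-4d\sigma}.
\]
Since $0\leqslant P_y\leqslant1$ on $L^2$, the inner product is at most $\Var f-\Var P_yf$. As $P_y$ does not increase Lipschitz constants we may iterate, and get $\Var P_y^\ell f\leqslant2e^{-4d\sigma}$. On the other hand, an $e^{2\sigma}$-Lipschitz function which differs from its mean by $1/\sigma$ at some point has variance at least $c\sigma^{-d-2}e^{-2d\sigma}$.
\end{proof}

\begin{lem}\label{lem:gap}
The norm of $P$ on the functions of mean zero in $L^2(m_\Omega)$ is at most $1-n^{-5}$.
\end{lem}

\begin{proof}
We have $P\geqslant0$ and $\langle f-Pf,f\rangle=\frac1{4|\Sigma|}\sum_{g\in\Sigma}\|f\circ g-f\|_2^2$. By the bound on the Kazhdan constant, it suffices to check that every invariant $f\in L^2(m_\Omega)$ is constant. We argue as in \cite{Gel1}.

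Fix $k\geqslant\log_2|G/G^\circ|$ with $\Omega_k(G)\neq\varnothing$, and assume $n\geqslant3k$. For a set $I$ of $k$ indices let $\Omega_I$ consist of those $x$ whose subtuple $x_I$ generates $G$. A generating $n$-tuple of $G/G^\circ$ has a generating subtuple of length $k$, so by Theorem \ref{thm:CG} these sets cover $\Omega$ up to a null set. On $\Omega_I$ the function $f$ is invariant under a dense group of translations of the remaining coordinates, so it depends only on $x_I$. If $I$ and $J$ are disjoint, then on $\Omega_I\cap\Omega_J$ it depends only on $x_I$ and also only on $x_J$. Thus it equals one and the same constant on $\Omega_I$ and on $\Omega_J$. Any two sets $I$ are disjoint from a common $J$, so $f$ is constant.
\end{proof}

Next we show that the walk stays away from non-generating tuples, using a drift function as in Eskin--Margulis \cite{EM}. For $y\in G$ and $x\in G^n$ define
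\[
a_y=1-\pi(y),\qquad Q(x)=\sum_{i=1}^na_{x_i}^Ta_{x_i},\qquad U(x)=n\tr Q(x)^{-1},
\]
with $U=\infty$ outside $\Omega$. Observe that $a_y^Ta_y=a_y+a_{y^{-1}}$ lies between $0$ and $4$, and is unchanged when $y$ is inverted.

\begin{lem}\label{lem:drift}
On $\Omega$ we have $PU\leqslant(1-\frac1{6n})U+\frac pn$. Moreover, for $g\in\Sigma$,
\[
|\log U(gx)-\log U(x)|\leqslant\min(\log3,\,9U(x)/n).
\]
\end{lem}

\begin{proof}
Write $Q=Q(x)$ and $Q'=Q(gx)$. A uniformly chosen move $g$ replaces the $i$-th term of $Q$ by $(a_y-a_z)^T(a_y-a_z)$, where $y=x_i^{\pm1}$ and $z=x_j^{\pm1}$, the signs and the pair $i\neq j$ being uniform. Thus $Q'\leqslant3Q$, and by symmetry $Q'\geqslant Q/3$. Also $\|Q'-Q\|\leqslant4$ and $\|Q^{-1}\|\leqslant U/n$. These bounds give the second assertion.

Put $b_y=a_yQ^{-1/2}$. Then $\sum_jb_{x_j}^Tb_{x_j}=1$, so $\|b_{x_j}\|\leqslant1$ and $\sum_j\|b_{x_j}\|^2\leqslant p$. We have
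\[
Q^{-1/2}Q'Q^{-1/2}=1+B-E,\qquad B=b_z^Tb_z,\quad E=b_y^Tb_z+b_z^Tb_y.
\]
With $V=(1+B)^{-1}\leqslant1-B/2$, the resolvent identity gives
\begin{align*}
(1+B-E)^{-1}&=V+VEV+VE(1+B-E)^{-1}EV\\
&\leqslant1-B/2+E+2\|B\|\|E\|+3\|E\|^2.
\end{align*}
The average of $B$ is $1/n$. The last two terms are at most $16\|b_y\|\|b_z\|^2$, whose average is at most $Cn^{-3/2}$ by Cauchy--Schwarz. Finally, the symmetric matrices $s_i=\frac12(a_{x_i}+a_{x_i^{-1}})$ add up to $Q/2$, so the average of $E$ is
\[
\frac2{n(n-1)}Q^{-1/2}\Big(\frac{Q^2}4-\sum_is_i^2\Big)Q^{-1/2}\leqslant\frac Q{2n(n-1)}.
\]
The average of $Q'^{-1}$ is therefore at most $(1-\frac1{3n})Q^{-1}+\frac1{2n(n-1)}$. Take traces, and recall that the walk moves with probability $1/2$.
\end{proof}

Let $\Omega^*=\{U\leqslant12p\}$. By the lemma,
\begin{equation}\label{eq:drift}
PU\leqslant\Big(1-\frac1{12n}\Big)U\qquad\text{on }\Omega\setminus\Omega^*.
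\end{equation}

To obtain an exponential rate, we need estimates that survive conditioning on events of probability $e^{-o(N)}$. An \emph{almost random walk} consists, for each $N$ in an infinite set of integers, of a point $X_0\in\Omega^*$ and a random sequence $(g_1,\dots,g_N)$ whose law has relative entropy $o(N)$ with respect to $\mu^{\otimes N}$. We write $X_t=g_t\cdots g_1X_0$, and $\nu_t$ for the law of $X_t$.

Let $\epsilon_t$ be the expected relative entropy, with respect to $\mu$, of the law of $g_{t+1}$ given $g_1,\dots,g_t$. By the chain rule $\sum_t\epsilon_t=o(N)$. So there is a set of \emph{good} times, omitting only $o(N)$ values of $t$, on which $\epsilon_t=o(1)$ uniformly. By Pinsker's inequality, at good times the law of $(X_t,g_{t+1})$ is $o(1)$-close to $\nu_t\otimes\mu$ in total variation.

\begin{lem}\label{lem:rec}
There is $R=R(G)$ such that for every almost random walk, uniformly over intervals $I\subseteq[0,N)$,
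\[
\sum_{t\in I}\nu_t(U>R)\leqslant n^{-10}|I|+o(N).
\]
\end{lem}

\begin{proof}
Let $u=\log U$. Choose $f\in C^2(\mathbb{R})$ with $f=0$ on $(-\infty,0]$, $f'=1$ on $[1,\infty)$ and $0\leqslant f''\leqslant2$. For $k\geqslant\log(12p)$ let $F=f(u-k)$. By (\ref{eq:drift}) and Jensen's inequality, $Pu\leqslant u-\frac1{12n}$ wherever $f'(u-k)\neq0$. Taylor's formula and Lemma \ref{lem:drift} now give
\[
PF-F\leqslant-\frac1{12n}\mathbf 1_{u\geqslant k+1}+\frac{Ce^{2k}}{n^2}\mathbf 1_{u\geqslant k-2}.
\]
We have $P^te^F(X_0)\leqslant1+P^tU(X_0)\leqslant1+12p$, so the variational formula for relative entropy yields $\E F(X_t)=o(N)$ uniformly in $t$. Since $F$ has bounded increments, at good times
\[
\E F(X_{t+1})-\E F(X_t)=\E(PF-F)(X_t)+o(1).
\]
Summing over $I$, we get
\[
\sum_{t\in I}\nu_t(u\geqslant k+1)\leqslant\frac{Ce^{2k}}n\sum_{t\in I}\nu_t(u\geqslant k-2)+o(N).
\]
Applying this eleven times proves the lemma.
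\end{proof}

We turn to the stability statement. It says that a measure which is invariant up to a small error can be corrected, at a cost proportional to that error, to one whose error is exponentially small.

Let $\Gamma$ be a group with a finite symmetric generating set $S\ni1$, acting on a measurable space. For finite measures $\alpha,\beta$ and a finite partition $\cQ$, consider the Hellinger distance $h_\cQ$, given by
\[
h_\cQ(\alpha,\beta)^2=\sum_{\omega\in\cQ}\Big(\sqrt{\alpha(\omega)}-\sqrt{\beta(\omega)}\Big)^2\leqslant\sum_{\omega\in\cQ}|\alpha(\omega)-\beta(\omega)|.
\]
It increases when $\cQ$ is refined. Given a finite partition $\cP$, set
\[
\cP_k=\bigvee_{|\gamma|\leqslant k}\gamma\cP,\qquad h_k=h_{\cP_k},\qquad e_k(\nu)=\max_{g\in S}h_k(g\nu,\nu).
\]
Observe that $\gamma\cP_k$ refines $\cP_{k-|\gamma|}$ and is refined by $\cP_{k+|\gamma|}$.

\begin{prop}\label{prop:heal}
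Suppose $\Gamma$ has property (T). There is $L$, depending only on $\Gamma$ and $S$, such that for every $\cP$, every $k$ and every finite measure $\nu$ there is a measure $\nu'$, of no greater mass, with
\[
h_0(\nu,\nu')\leqslant Le_k(\nu),\qquad e_0(\nu')\leqslant2^{-\lfloor k/L\rfloor}e_k(\nu).
\]
\end{prop}

\begin{proof}
Every affine isometric action of $\Gamma$ on a Hilbert space has a fixed point, and its orthogonal representations have a uniform spectral gap \cite{BHV}. Hence some convolution power $\lambda$ of the uniform measure on $S$ has the following property: in every such action, if the elements of $S$ move $v$ by at most $1$, then they move $\sum_\gamma\lambda(\gamma)\gamma v$ by at most $1/8$. We need a local version of this, of the kind used by Fisher and Margulis \cite{FM}.

\begin{claim*}
The following holds for all large $b$. Let $(v_\gamma)_{|\gamma|\leqslant b}$ be vectors in a real Hilbert space such that
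\[
\|v_\gamma-v_{\gamma g}\|\leqslant1,\qquad\big|\|v_{\eta\gamma}-v_{\eta\gamma'}\|^2-\|v_\gamma-v_{\gamma'}\|^2\big|\leqslant1/b
\]
whenever $g\in S$, $|\eta|\leqslant b$ and the vectors involved are defined. Then $\|\sum_\gamma\lambda(\gamma)(v_{g\gamma}-v_\gamma)\|\leqslant1/4$ for all $g\in S$.
\end{claim*}

Indeed, along a sequence of counterexamples with $b\to\infty$ the kernels $\|v_\gamma-v_{\gamma'}\|^2$ subconverge to a left-invariant kernel of negative type. This limit has the form $\|\gamma v-\gamma'v\|^2$ for an affine isometric action. The norm in the conclusion is a continuous function of finitely many values of the kernel, so we contradict the choice of $\lambda$.

Fix such a $b\geqslant64$, with $\lambda$ supported in the ball of radius $b-1$. We will find $L_0$ such that, for $k\geqslant L_0$ and $e=e_k(\nu)$, there is $\nu'$ of no greater mass with
\begin{equation}\label{eq:half}
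e_{k-L_0}(\nu')\leqslant e/2,\qquad h_{k-L_0}(\nu,\nu')\leqslant be.
\end{equation}
Iterating this proves the proposition with $L=\max(L_0,2b)$. We may assume $e>0$.

For $j\leqslant k-b$, $|\gamma|\leqslant b$ and $g\in S$ we have $h_j(\gamma\nu,\gamma g\nu)\leqslant e$. So for $|\gamma|,|\gamma'|\leqslant b$ the numbers $h_j(\gamma\nu,\gamma'\nu)^2$ are at most $4b^2e^2$, and they increase with $j$. If $L_0$ is large in terms of $b$ and $|S|$, the pigeonhole principle gives $j$ with $k-L_0+b\leqslant j\leqslant k-2b$ such that
\begin{equation}\label{eq:plateau}
h_{j+b}(\gamma\nu,\gamma'\nu)^2-h_{j-b}(\gamma\nu,\gamma'\nu)^2\leqslant e^2/b\qquad(|\gamma|,|\gamma'|\leqslant b).
\end{equation}
For $|\eta|\leqslant b$, the number $h_j(\eta\gamma\nu,\eta\gamma'\nu)^2$ lies between the two terms on the left. The claim therefore applies to the vectors $v_\gamma=e^{-1}\big(\sqrt{\gamma\nu(\omega)}\big)_{\omega\in\cP_j}$.

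For $g\in S$ and a finite partition $\cQ$, define a measure on the unions of cells of $\cQ$ by
\[
M^g_\cQ(\omega)=\Big(\sum_\gamma\lambda(\gamma)\sqrt{g\gamma\nu(\omega)}\Big)^2\qquad(\omega\in\cQ).
\]
The claim says that $h_j(M^g_{\cP_j},M^1_{\cP_j})\leqslant e/4$. By Cauchy--Schwarz, if $\cQ'$ refines $\cQ$ then $M^g_{\cQ'}\leqslant M^g_\cQ$ on the cells of $\cQ$. The mass of $M^g_\cQ$ is that of $\nu$ minus
\[
\frac12\sum_{\gamma,\gamma'}\lambda(\gamma)\lambda(\gamma')\,h_\cQ(g\gamma\nu,g\gamma'\nu)^2.
\]

Let $\nu'$ be any measure extending $M^1_{\cP_{j+1}}$. Then $g\nu'$ extends $M^g_{g\cP_{j+1}}$, and $g\cP_{j+1}$ lies between $\cP_j$ and $\cP_{j+2}$. So $g\nu'\leqslant M^g_{\cP_j}$ on $\cP_j$, and by (\ref{eq:plateau}) their masses differ by at most $e^2/64$. Thus $h_j(g\nu',M^g_{\cP_j})\leqslant e/8$ for every $g\in S$, including $g=1$. It follows that $e_j(\nu')\leqslant e/2$. Since $h_j(\nu,M^1_{\cP_j})\leqslant(b-1)e$, we also get $h_j(\nu,\nu')\leqslant be$. This proves (\ref{eq:half}).
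\end{proof}

We now set up the entropies. Let $Z_1,\dots,Z_n$ be Brownian motions on $G^\circ$ starting at $1$, independent of each other and of all other random variables. For $s\geqslant0$ let $Z_i^s$ be the position at time $e^{-2s}$. Its law is conjugation invariant, and its density $k_s$ satisfies the standard heat kernel bounds
\begin{equation}\label{eq:heat}
\E\rho(Z_i^s,1)^2\leqslant Ce^{-2s},\qquad k_s\leqslant Ce^{ds},\qquad\int_{G^\circ}\frac{|\nabla k_s|^2}{k_s}\,dm\leqslant Ce^{2s}.
\end{equation}
By convexity, the last two bounds hold for every average of translates of $k_s$. If $x$ is a random tuple with law $\nu$, we call $Y_i^s=x_iZ_i^s$ the \emph{observation of $x_i$ at scale $s$}, and we denote the law of $Y^s=(Y_i^s)_i$ by $\nu^s$.

For a random variable $Y$ in a power of $G$, let $D(Y)\geqslant0$ be the relative entropy of its law with respect to $m$. Let $D(Y\mid W)$ be the expected relative entropy of its conditional law given $W$. We have the chain rule $D(Y,Y')=D(Y')+D(Y\mid Y')$, and the identity
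\begin{equation}\label{eq:MI}
D(Y\mid W)=D(Y)+\MI(W;Y),
\end{equation}
where $\MI$ is mutual information. A coarser observation is obtained from a finer one by multiplying by independent noise. So if $W$ consists of observations of coordinates other than $i$, then $D(Y_i^s\mid W)$ increases with $s$ and with each of the scales in $W$. Writing $Y_{-i}$ for a tuple with its $i$-th entry removed, put
\[
\delta_i(s)=D(Y_i^s\mid Y_{-i}^s),\qquad q(\nu,s)=\frac1{ns}\sum_{i=1}^n\delta_i(s).
\]
One may think of $q$ as the missing dimension per coordinate. By (\ref{eq:heat}) and the chain rule,
\begin{equation}\label{eq:basic}
\delta_i(s)\leqslant ds+C,\qquad D(Y^s)\leqslant ns\,q(\nu,s).
\end{equation}
Finally, let $h(\alpha,\beta)$ be the $L^2$ distance between the square roots of the densities of $\alpha$ and $\beta$. Recall that $h^2$ is bounded by relative entropy, and that $h$ decreases under Markov kernels. We measure the failure of invariance at scale $s$ by
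\[
\cE(\nu,s)=\frac1{|\Sigma|}\sum_{g\in\Sigma}h\big((g\nu)^s,\nu^s\big)^2.
\]

\begin{prop}\label{prop:gain}
There is $\beta=\beta(G)\in(0,1)$ such that
\[
q(\nu,\beta s)\leqslant C\,\cE(\nu,s)+C\,\nu(U>R)+o(1)
\]
as $s\to\infty$, uniformly over probability measures $\nu$ on $G^n$.
\end{prop}

\begin{proof}
We work with a bounded number of coordinates at a time, so that the constants do not depend on $n$. Let $r=\lceil512pR^2\rceil$, and let $\cK\subseteq\Omega_r(G)$ be the compact set of $y$ with $\frac1r\sum_ja_{y_j}^Ta_{y_j}\geqslant\frac1{4R}$. Choose a Lipschitz function $\chi:G^r\to[0,1]$ which equals $1$ on $\cK$ and has compact support in $\Omega_r(G)$.

If $U(x)\leqslant R$ then $Q(x)\geqslant n/R$, so for each $i$ the mean of $a_{x_j}^Ta_{x_j}$ over $j\neq i$ is at least $\frac1{2R}$. The mean over a random set $J\not\ni i$ of $r$ indices has variance at most $16p/r$ in the Hilbert--Schmidt norm. By Chebyshev's inequality,
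\begin{equation}\label{eq:aux}
\E_J\,\chi(x_J)\geqslant1/2\qquad\text{whenever }U(x)\leqslant R.
\end{equation}

Let $\sigma=\beta s$, with $\beta$ to be chosen, and fix $i$. Let $B\subseteq G^n$ be the set on which the conditional density of $Y_i^\sigma$ given $Y_{-i}^\sigma$ exceeds $\sigma$, and let $\varphi_i(x)=\Pb(xZ^\sigma\in B)$. By (\ref{eq:heat}), $\Lip(\varphi_i)\leqslant C_ne^\sigma$ and
\begin{equation}\label{eq:deltaB}
\delta_i(\sigma)\leqslant\log\sigma+(d\sigma+C)\int\varphi_i\,d\nu.
\end{equation}
Every fibre of $B$ in the $i$-th direction has measure at most $1/\sigma$. Hence $\int\varphi_i\,dm(x_i)\leqslant1/\sigma$ for all values of the other coordinates.

Now fix $J$ as well. Let $\Gamma=\SAut(F_{r+1})$ act on the coordinates in $J\cup\{i\}$, and let $S$ consist of the identity and the Nielsen moves among these coordinates. Put $\psi(x)=\chi(x_J)\varphi_i(x)$. We will show that
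\begin{equation}\label{eq:local}
\int\psi\,d\nu\leqslant C\sum_{g\in S}h\big((g\nu)^s,\nu^s\big)^2+o(1).
\end{equation}
The average of the sum over $i$ and $J$ is $(|S|-1)\cE(\nu,s)$, so (\ref{eq:aux}), (\ref{eq:deltaB}) and (\ref{eq:local}) prove the proposition.

Embed $G^n$ smoothly in a Euclidean space, and let $\cP$ be the partition induced by a randomly translated cubical grid of side $e^{-s/2}$. Its cells have diameter at most $C_ne^{-s/2}$, and it separates two given points $x,x'$ with probability at most $C_ne^{s/2}\rho(x,x')$. Let $k=\lfloor s/(4\log(2|S|))\rfloor$. There are at most $|S|^k$ elements of length at most $k$, and each is $2^k$-Lipschitz. So $\cP_k$ separates $x$ from $xZ^s$ with probability at most $C_ne^{-s/4}$. We fix a translate of the grid for which such a bound holds on average over $x$ with respect to each $g\nu$, $g\in S$. Then $h_k(g\nu,(g\nu)^s)=o(1)$ for $g\in S$, and hence
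\[
e_k(\nu)^2\leqslant\sum_{g\in S}h\big((g\nu)^s,\nu^s\big)^2+o(1).
\]

Let $\nu'$ be given by Proposition \ref{prop:heal}. It has mass at most $1$, and $e_0(\nu')\leqslant Ce^{-cs}$ for some $c\leqslant1/2$ depending only on $r$. Therefore
\begin{equation}\label{eq:almostinv}
\Big|\int f\circ g\,d\nu'-\int f\,d\nu'\Big|\leqslant C_n\|f\|e^{-cs}
\end{equation}
for all $g\in S$ and Lipschitz $f$. We choose $\beta=c/4$.

Let $\psi_\ell$ be obtained from $\psi$ by applying $P_{x_J}^\ell$ in the variable $x_i$. Then $\psi_{\ell+1}$ is an average of functions $\psi_\ell\circ g$ with $g\in S$. Multiplying $x_i$ by a word of length $\ell$ in $x_J$ is an $(\ell+1)$-Lipschitz map, so $\|\psi_\ell\|\leqslant C_n(\ell+1)e^\sigma$. For $\ell=\lceil e^\sigma\rceil$, Lemma \ref{lem:SK} applied to the support of $\chi$ gives $\psi_\ell\leqslant2/\sigma$. Using (\ref{eq:almostinv}) $\ell$ times,
\[
\int\psi\,d\nu'\leqslant2/\sigma+C_ne^{3\sigma-cs}=o(1).
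\]
Finally, $\psi$ takes values in $[0,1]$ and oscillates by $o(1)$ on each cell $\omega$ of $\cP$, while
\[
\nu(\omega)\leqslant2\nu'(\omega)+2\big(\sqrt{\nu(\omega)}-\sqrt{\nu'(\omega)}\big)^2.
\]
Thus $\int\psi\,d\nu\leqslant2h_0(\nu,\nu')^2+o(1)\leqslant Ce_k(\nu)^2+o(1)$, which gives (\ref{eq:local}).
\end{proof}

It remains to bound the entropy destroyed by a move. We use the following elementary relative of the HWI inequality of Otto and Villani \cite{OV}.

\begin{lem}\label{lem:HWI}
Let $y,y'$ be random elements of $G$ which always lie in the same component, and let $Z$ be independent of $(y,y')$, with density $k_s$. Then
\[
|D(yZ)-D(y'Z)|\leqslant Ce^s\big(\E\rho(y,y')^2\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $(y_\tau)_{\tau\in[0,1]}$ be a minimising geodesic from $y$ to $y'$, and let $f_\tau$ be the density of $y_\tau Z$. The path $y_\tau Z$ has speed $\rho(y,y')$, and
\[
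\frac d{d\tau}D(y_\tau Z)=\int(\partial_\tau f_\tau)\log f_\tau\,dm=\E\Big\langle\nabla\log f_\tau(y_\tau Z),\frac d{d\tau}(y_\tau Z)\Big\rangle.
\]
Apply Cauchy--Schwarz and the last bound in (\ref{eq:heat}).
\end{proof}

The move $x_i\mapsto x_ix_j$ costs almost nothing if $x_j$ is known more accurately than $x_i$. We will arrange that this extra knowledge of $x_j$ is nearly free, by observing a random number of coordinates more accurately in advance. This is the pinning device of \cite{Mon,RT}.

Let $K=10\log n$ and $M=\lfloor\sqrt n\rfloor$. For large $s$ let $A=2\lfloor s/(4K)\rfloor$, so that
\[
s/3\leqslant AK\leqslant(A+2)K\leqslant s.
\]
Choose a set of indices $I$ by first choosing its size uniformly in $\{0,\dots,M-1\}$, and then choosing uniformly among the sets of that size. Let $Y^{a,I}$ observe the coordinates in $I$ at scale $(a+1)K$ and the others at scale $aK$. Define
\[
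\Phi_s(\nu)=\frac1A\sum_{a=1}^A\E_I\,D(Y^{a,I}).
\]
For at least half of the values of $a$ we have $aK\geqslant s/6$. Together with (\ref{eq:basic}) this gives
\begin{equation}\label{eq:Phi}
\tfrac12D(Y^{s/6})\leqslant\Phi_s(\nu)\leqslant ns\,q(\nu,s).
\end{equation}

\begin{lem}\label{lem:loss}
Let $\Delta_g(\nu)=\Phi_s(g\nu)-\Phi_s(\nu)$. Then $|\Delta_g(\nu)|\leqslant C_n$ for $g\in\Sigma$, and
\[
\frac1{|\Sigma|}\sum_{g\in\Sigma}\Delta_g(\nu)\leqslant C\frac{\log n}{\sqrt n}\,q(\nu,s)+Cn^{-10}.
\]
Moreover, $\Delta_g$ is uniformly continuous for total variation, uniformly in $s$.
\end{lem}

\begin{proof}
Suppose $g$ replaces $x_i$ by $x_ix_j$; the other three types of move are treated in the same way. Fix $a$ and $I$. Let $s_i$ be the scale at which the $i$-th coordinate is observed, and write $Z=Z_i^{s_i}$, $W=Y^{a,I}_{-i}$ and $\hat x_j=Y_j^{s_i+K}$. The move does not change $W$, so it changes $D(Y^{a,I})$ by $D(x_ix_jZ\mid W)-D(x_iZ\mid W)$. Applying Lemma \ref{lem:HWI} conditionally on $(W,\hat x_j)$, and using (\ref{eq:heat}), we get
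\begin{align*}
D(x_ix_jZ\mid W)&\leqslant D(x_ix_jZ\mid W,\hat x_j)\\
&\leqslant D(x_i\hat x_jZ\mid W,\hat x_j)+Ce^{-K}=D(x_iZ\mid W,\hat x_j)+Cn^{-10}.
\end{align*}
The equality holds because the law of $Z$ is conjugation invariant and $m$ is translation invariant. So, up to $Cn^{-10}$, the change is at most
\[
\Lambda=D(x_iZ\mid W,\hat x_j)-D(x_iZ\mid W).
\]
By monotonicity in the scales,
\begin{equation}\label{eq:crude}
0\leqslant\Lambda\leqslant\delta_i((a+2)K)-\delta_i(aK).
\end{equation}
The sum of the right-hand side over $a$ is at most $2\delta_i(s)$. Hence $\Delta_g(\nu)\leqslant C_n$, and the lower bound follows from $\Delta_g(\nu)=-\Delta_{g^{-1}}(g\nu)$.

Now keep $a$ and $i$ fixed, and average over $j$ and $I$. The event $i\in I$ has probability at most $M/n$, and on it we use (\ref{eq:crude}). If $i\notin I$, then
\[
\Lambda=F(I\cup\{j\})-F(I),\qquad\text{where }F(I)=D(Y_i^{aK}\mid Y^{a,I}_{-i}).
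\]
Let $F_k$ be the mean of $F$ over the sets of size $k$ not containing $i$. Then $F_k$ increases with $k$, and the contribution of the event $i\notin I$ is at most
\[
\frac1M\sum_{k=0}^{M-1}(F_{k+1}-F_k)\leqslant\frac{\delta_i((a+1)K)-\delta_i(aK)}M.
\]
Averaging over $a$ and $i$, the mean of $\Lambda$ is at most $(2M/n+1/M)\,s\,q(\nu,s)/A$. Since $s/A\leqslant3K$, this proves the displayed inequality.

For the last assertion, write two probability measures as $(1-\tau)\alpha+\tau\alpha_1$ and $(1-\tau)\alpha+\tau\alpha_2$, where $\tau$ is their total variation distance. By (\ref{eq:MI}), $\Phi_s$ is affine on such mixtures up to an error bounded by the binary entropy $H(\tau)$. The two values of $\Delta_g$ thus differ by at most $2C_n\tau+4H(\tau)$.
\end{proof}

Comparing the gain with the loss shows that the walk acquires almost full dimension.

\begin{prop}\label{prop:dim}
There is $\kappa=\kappa(G,n)>0$ such that every almost random walk satisfies
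\[
D(X_NZ^{\kappa N})\leqslant n^{-7}\kappa N
\]
for all large $N$.
\end{prop}

\begin{proof}
Let $s\leqslant N/(3n^2)$ be a fixed positive multiple of $N$. Let $w_g=\Pb(g_{t+1}=g)$, and let $\nu_{t,g}$ be the law of $X_t$ given $g_{t+1}=g$. Then $\nu_t=\sum w_g\nu_{t,g}$ and $\nu_{t+1}=\sum w_g\,g\nu_{t,g}$. Using (\ref{eq:MI}) and $\MI(g_{t+1};X_t)\leqslant\epsilon_t$, we obtain
\begin{align*}
\sum_gw_g\Phi_s(\nu_{t,g})&\leqslant\Phi_s(\nu_t)+\epsilon_t,\\
\sum_gw_g\Phi_s(g\nu_{t,g})&\geqslant\Phi_s(\nu_{t+1})+\tfrac12\MI(g_{t+1};X_{t+1}Z^{s/6}).
\end{align*}
At a good time $w_g=\mu(g)+o(1)$, and $\nu_{t,g}$ is $o(1)$-close to $\nu_t$ in total variation. So
\[
\MI(g_{t+1};X_{t+1}Z^{s/6})\geqslant\sum_g\mu(g)\,h\big((g\nu_t)^{s/6},\nu_{t+1}^{s/6}\big)^2-o(1)\geqslant\tfrac14\cE(\nu_t,s/6)-o(1),
\]
by the triangle inequality and $\mu(1)=1/2$. With Lemma \ref{lem:loss}, this gives at good times
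\begin{equation}\label{eq:step}
\Phi_s(\nu_{t+1})-\Phi_s(\nu_t)+\tfrac18\cE(\nu_t,s/6)\leqslant C\frac{\log n}{\sqrt n}\,q(\nu_t,s)+Cn^{-10}+o(1).
\end{equation}
At the other times the left-hand side is at most $C_n+\epsilon_t$, so together they contribute $o(N)$.

Let $T=T(s)=\lceil n^2s\rceil$, and let $\theta(s)$ be the mean of $q(\nu_t,s)$ over $N-2T\leqslant t<N$. There is $t_1\in[N-2T,N-T)$ with $q(\nu_{t_1},s)\leqslant2\theta(s)$, and then $\Phi_s(\nu_{t_1})\leqslant2T\theta(s)/n$ by (\ref{eq:Phi}). Summing (\ref{eq:step}) over $t_1\leqslant t<N$, we get
\begin{equation}\label{eq:sum}
\Phi_s(\nu_N)+\frac18\sum_{t=N-T}^{N-1}\cE(\nu_t,s/6)\leqslant CT\Big(\frac{\log n}{\sqrt n}\,\theta(s)+n^{-10}\Big)+o(N).
\end{equation}

Put $b=\beta/6$. For large $N$ we have $bT(s)\leqslant2T(bs)\leqslant T(s)$. Hence Proposition \ref{prop:gain}, Lemma \ref{lem:rec} and (\ref{eq:sum}) give
\[
\theta(bs)\leqslant\frac1{bT}\sum_{t=N-T}^{N-1}q(\nu_t,bs)\leqslant C\frac{\log n}{\sqrt n}\,\theta(s)+Cn^{-10}+o(1).
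\]
The constant $C$ does not depend on $n$, so we may assume the coefficient of $\theta(s)$ is at most $1/2$.

Start at $s=N/(3n^2)$, where $\theta(s)\leqslant d+o(1)$, and iterate $\ell=\lceil10\log_2n\rceil$ times. At $s_*=b^\ell N/(3n^2)$ we obtain $\theta(s_*)\leqslant Cn^{-10}+o(1)$. One more use of (\ref{eq:sum}), together with (\ref{eq:Phi}), shows
\[
D(X_NZ^{s_*/6})\leqslant Cn^{-8}s_*+o(N).
\]
The proposition follows with $\kappa=b^\ell/(18n^2)$.
\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of the Main Theorem]
Let $\bar\Omega$ be the set of tuples whose image generates $G/G^\circ$. It is an invariant union of components of $G^n$, and by Theorem \ref{thm:CG} the set $\Omega$ is conull in it. After subtracting a constant, multiplying by the indicator of $\bar\Omega$ and rescaling, we may assume that $\varphi$ vanishes outside $\bar\Omega$, has mean zero and satisfies $\|\varphi\|\leqslant1$.

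Suppose first that the walk starts at $x\in\Omega^*$. Every large $t$ can be written as $N+\tau$ with $\kappa N/3\leqslant\tau\leqslant\kappa N/2$. Put $\psi=P^\tau\varphi$ and $\eta=\exp(-n^{-5}\tau/2)$. By Lemma \ref{lem:gap} we have $\|\psi\|_{L^2(m)}\leqslant\eta^2$, so the set $B=\{|\psi|>\eta\}$ satisfies $m(B)\leqslant\eta^2$.

\begin{claim*}
There is $\varepsilon=\varepsilon(G,n)>0$ such that, for all large $N$ and all $x,\tau,\varphi$ as above, the product replacement walk from $x$ satisfies $\Pb(|\psi(X_N)|>2\eta)\leqslant e^{-\varepsilon N}$.
\end{claim*}

Otherwise there is a sequence of choices, with $N\to\infty$, for which this event has probability $e^{-o(N)}$. Conditioning on it produces an almost random walk. Since $\Lip(\psi)\leqslant2^\tau$ and $2^\tau e^{-\kappa N}=o(\eta)$, the conditioned walk satisfies $X_NZ^{\kappa N}\in B$ with probability $1-o(1)$. Therefore
\[
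D(X_NZ^{\kappa N})\geqslant(1-o(1))\log\frac1{m(B)}-\log2\geqslant(1-o(1))\,n^{-5}\kappa N/3,
\]
contradicting Proposition \ref{prop:dim}. This proves the claim.

It follows that $|P^t\varphi(x)|=|\E\psi(X_N)|\leqslant2\eta+e^{-\varepsilon N}$ for large $t$. So there is $c_n>0$ such that $|P^t\varphi|\leqslant C_ne^{-c_nt}$ on $\Omega^*$, for all $t$.

Now let $x\in\Omega\setminus\Omega^*$. By (\ref{eq:drift}), the probability that the walk from $x$ avoids $\Omega^*$ up to time $t/2$ is at most $U(x)(1-\frac1{12n})^{\lfloor t/2\rfloor}$. By the strong Markov property, after decreasing $c_n$,
\[
|P^t\varphi(x)|\leqslant C_nU(x)e^{-c_nt}.
\]
Finally, $U\leqslant C_n/\det Q$, and $\det Q$ is a real analytic function on $G^n$ with zero set $G^n\setminus\Omega$. By the \L ojasiewicz inequality, $U(x)\leqslant C_n\,\rho(x,G^n\setminus\Omega)^{-\alpha_n}$ for some $\alpha_n>0$.
\end{proof}

\section{An Example}

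We close by showing that semisimplicity of $G^\circ$ is necessary.

\begin{example}
For $G=\mathbb{R}/\mathbb{Z}$, a generating tuple which is approximated well enough by torsion tuples equidistributes as slowly as we wish.
\end{example}

This phenomenon is familiar from \cite{BFLM}, and it occurs in every compact Lie group excluded from the Main Theorem. Write
\[
w_t(x)=\sup_{\|\varphi\|\leqslant1}\Big|P^t\varphi(x)-\int\varphi\,dm_\Omega\Big|.
\]

\begin{prop}
Suppose $G^\circ$ is not semisimple, $n\geqslant2$ and $\Omega\neq\varnothing$. For every sequence $\varepsilon_t\to0$ there is $x\in\Omega$ such that $w_t(x)>\varepsilon_t$ for infinitely many $t$.
\end{prop}

\begin{proof}
The identity component of $G/[G^\circ,G^\circ]$ is a non-trivial torus $T$. Like every compact Lie group, this quotient has a finite subgroup $F$ meeting all its components. The torsion points of $T$ together with $F$ generate a dense locally finite subgroup. Hence the non-generating tuples are dense in $G^n$.

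If $x$ generates a proper closed subgroup $H$, the walk from $x$ stays in $H^n$. Testing on the distance to $H^n$, which is positive on $\Omega$, we see that $\inf_tw_t(x)>0$. Each $w_t$ is continuous, so $\bigcup_{t\geqslant k}\{w_t>\varepsilon_t\}$ is open and dense for every $k$. The set $\Omega$ is a $G_\delta$, and by Theorem \ref{thm:CG} it is dense in a union of components of $G^n$. Baire's theorem now provides the required $x$.
\end{proof}

\begin{rem}
For large $n$, then, product replacement converges exponentially from every generating tuple exactly when $G^\circ$ is semisimple. Our argument does not reach the full range $n\geqslant3$ of \cite{NO}: both Lemma \ref{lem:drift} and the comparison of gain and loss need $n$ to be large in terms of $G$. Nor does the theorem settle the spectral gap conjecture for the ordinary random walk, since the entries obtained after $t$ moves are words whose length may be exponential in $t$.
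\end{rem}

\end{document}
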